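\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\pr}{\operatorname{pr}}

\title{Rank-two attractors in the fourteen hypergeometric families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, over the whole complex parameter line, the rank-two attractors with absolute Hodge projector in the fourteen hypergeometric families of Calabi--Yau threefolds. Away from the three singular parameters, twelve families have none, among them the mirror quintic. The mirror bicubic has exactly one. The family $X_{4,3}$ has at most one, which is rational and congruent modulo $7^3$ to the point found numerically. Under the Hodge conjecture there are no other rank-two attractors. Unconditionally, the four-dimensional Galois representation of every other smooth rational fibre is absolutely irreducible for all $\ell\ge5$. For each family, the proof locates the $\overline{\Q}_p$-points at which the local Galois representation splits, for a single prime $p\le11$.
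\end{abstract}

\maketitle

\section{Introduction}

A fibre in a one-parameter family of Calabi--Yau threefolds is a rank-two attractor when $H^{3,0}\oplus H^{0,3}$ is the complexification of a rational plane \cite{Moo98}. Candidates are found by looking for Frobenius polynomials that factor at many primes \cite{COES20}, \cite[Appendix~D]{BEKK22}. In the fourteen hypergeometric families, with the conifold placed at $t=1$, this search produced the points $t=-1/8$ of the bicubic $X_{3,3}$ and $t=-4$ of $X_{4,3}$ \cite{BKSZ22}. We study whether the list is complete.

Recent work treats individual points. Chuang and Tseng relate the periods at an attractor to critical $L$-values, given an algebraic projector and a modular correspondence, and construct both for the Fermat sextic \cite{CT26}. Chen and Scheidegger prove that the bicubic splits at $t=-1/8$, motivically over $\Q$ \cite{CS26}. Points of other operators are certified in \cite{XW26,GGKP26}. To our knowledge, the attractors had not been determined in any family with Zariski dense monodromy in $\mathrm{Sp}_4$, even among the rational fibres of the mirror quintic.

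We call an attractor absolute if its projector is an absolute Hodge class. This holds if the projector is algebraic, as is assumed in \cite{CT26}, and it always holds under the Hodge conjecture. Our main theorem, Theorem~\ref{main}, concerns all $t\in\mathbb C\setminus\{0,1\}$, with no bound on degree or height. Twelve of the families have no absolute rank-two attractor. The only one in $X_{3,3}$ is $t=-1/8$. The family $X_{4,3}$ has at most one, and it is a rational number congruent to $-4$ modulo $7^3$. We do not prove that $t=-4$ is an attractor. If it is an absolute one, as the computations of \cite{BKSZ22} suggest, the list consists of exactly two points. Corollary~\ref{irreducible} gives the unconditional irreducibility of the Galois representations of all other rational fibres.

An absolute attractor splits the $p$-adic realization for every embedding of its parameter in $\Qb_p$. As in the method of Lawrence and Venkatesh \cite{LV20}, the Frobenius module is constant on a residue disc and only the Hodge filtration moves. A splitting imposes two analytic equations on one variable. Fu showed that at an ordinary $\Z_p$-point it forces the parameter to be fixed by the excellent Frobenius of Beukers and Vlasenko \cite{Fu26,BV23}. This accounts for one equation, which selects a point in each disc. We use the other equation to eliminate the discs. Both become explicit through a truncated hypergeometric series with a shift parameter, of the kind used at $t=1$ in \cite{LTYZ21}.

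A statement for all parameters requires two further steps. A disc contains points of arbitrarily large ramification, and the periods are unbounded on it. We exclude these points by iterating a Frobenius lift that preserves approximate solutions. The discs of the conifold and of infinity contain solutions at their centres, so no congruence can exclude them. There we compare the Newton polygons of the two periods that would have to vanish.

Section~\ref{prelim} fixes the realizations and computes the Cartier operator. Section~\ref{discs} treats each kind of residue disc. Section~\ref{families} applies the results to the fourteen families. Section~\ref{conclusion} lists consequences. Appendix~\ref{data} contains the finite calculations.

\section{Preliminaries and normalizations}\label{prelim}

Write $\cO$ for the valuation ring of $\Qb_p$, with $v(p)=1$. Representations are cohomological, and $\Q_p(-j)$ has Hodge weight $j$ and Frobenius slope $j$.

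\subsection{The families and their attractors}

Table~\ref{tab1} lists the families $X_d$, with degrees $d=(d_i)$ and weights $w=(w_j)$. Put $\Lambda=\prod d_i^{d_i}/\prod w_j^{w_j}$ and $z=t/\Lambda$. The exponents $0<\alpha_1\le\dots\le\alpha_4<1$ satisfy $\alpha_{5-i}=1-\alpha_i$ and
\[
\frac{\prod_i(d_in)!}{\prod_j(w_jn)!}=\Lambda^nR_n(0),\qquad
R_n(y)=\prod_{i=1}^4\frac{(\alpha_i+y)_n}{(1+y)_n}.
\]
With $\theta=t\,d/dt$, the Picard--Fuchs operator on $U=\mathbb P^1\setminus\{0,1,\infty\}$ is
$\mathcal L=\theta^4-t\prod_i(\theta+\alpha_i)$.
Its monodromy is absolutely irreducible \cite{BH89}.

We use one model for all the families. Let $M$ be the common denominator of the $\alpha_i$ and put
\[
Y_t\colon\quad x_1x_2x_3x_4=t,\qquad \eta^M=\prod_i(1-x_i)^{M\alpha_i},\qquad x_i\ne0,1.
\]
The eigenspace of a faithful character of $\mu_M$ in the cohomology of $Y_t$ is a multiplicative convolution of four systems of rank one. It has rank four, lies in degree three, agrees with its compactly supported version and is pure \cite[Chapters~5 and~8]{Kat90}. Its Hodge numbers are $(1,1,1,1)$ \cite{Fed18}. The group $(\Z/M)^\times$ permutes the exponents modulo $\Z$. It therefore acts on $Y_t$ over $\Q$ by permuting the $x_i$, and it permutes the faithful eigenspaces simply transitively. Let $V_t$ be the invariants in their sum.

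For rational $t$ the representations $V_{t,\ell}$ have rank four and rational Frobenius traces independent of $\ell$. They carry a perfect alternating pairing into $\Q_\ell(-3)$. The de Rham realization is generated by a section $\Omega$ of $F^3$ with $\mathcal L\Omega=0$, corresponding to the Euler form $\eta^{-1}\,d\log x_1\wedge d\log x_2\wedge d\log x_3$. We scale its pairing so that
\begin{equation}\label{yukawa}
\langle\Omega,\theta\Omega\rangle=\langle\Omega,\theta^2\Omega\rangle=0,\qquad
\langle\Omega,\theta^3\Omega\rangle=(1-t)^{-1}.
\end{equation}

Take any smooth projective family of threefolds over $\Q$ with $h^{3,0}=1$ and Picard--Fuchs operator $\mathcal L$. Its rank-four summand is geometrically isomorphic to $V$. The space of isomorphisms is a Galois character of Hodge weight zero, hence of finite order. The splittings considered below are therefore the same for the mirror families as for $V$.

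\begin{definition}
A point $t\in U(\mathbb C)$ is a \emph{rank-two attractor} if $V_t$ contains a rational plane of type $(3,0)+(0,3)$. It is \emph{absolute} if the orthogonal projector onto this plane is an absolute Hodge class \cite{Del82}, on $Y_t$ or on the fibre of one of these families. A point $t\in U(\Qb_p)$ is \emph{split} if, over some finite extension of $\Q_p(t)$, the representation $V_{t,p}$ is the orthogonal sum of two nondegenerate planes.
\end{definition}

\subsection{The $p$-adic realization}

From now on $p\ge5$ and $p\nmid M$. Choose $\psi$ with $\psi^M=1/t$. For a residue disc, let $D$ be its space of horizontal sections, allowing logarithms when the disc contains $0$, $1$ or $\infty$. Parallel transport identifies each de Rham fibre over the disc with a scalar extension of $D$.

\begin{proposition}\label{comparison}
The connection of $V$ underlies a convergent $F$-isocrystal on $U_{\F_p}$, which extends to a logarithmic $F$-isocrystal on the complete $\psi$-line. Let $K/\Q_p$ be finite and let $t\in U(K)$, with $\psi\in K$. Then $V_{t,p}$ is semistable. Its $(\varphi,N)$-module is $D$, with the Hodge filtration of the fibre at $t$. The operator $N$ is zero in a nonsingular disc and a nonzero multiple of the residue in a singular disc.
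\end{proposition}

\begin{proof}
Compactify the torus of the $x_i$ by the fan cut out by the coordinate hyperplanes and the hyperplane of coordinate sum zero. Then $t=\prod x_i$ extends to a morphism to $\mathbb P^1$ with reduced fibres over $0$ and $\infty$. On each toric stratum, the $x_i$ that are neither $0$ nor $\infty$ form part of a basis of the character lattice. On a boundary stratum where $t\ne0,\infty$, the same holds after adjoining $t$. Thus the toric boundary, the divisors $x_i=1$ and the fibre $t=1$ define a log smooth structure over $\Z$ away from $(1,1,1,1)$. At that point the last five divisors have tangent hyperplanes in general position. After blowing it up, the morphism $t$ is log smooth. Adjoining $\eta$ and $\psi$ gives Kummer log \'etale covers of degree prime to $p$. We obtain a proper saturated log smooth family over $\Z_p$, on which the automorphisms defining $V$ act.

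The relative log crystalline cohomology of such a family is a logarithmic $F$-isocrystal, compatible with base change. The Hyodo--Kato isomorphism for a fibre is parallel transport from the centre of its disc \cite{HK94,Fal02}. The semistable comparison theorem, with horizontal boundary, identifies the resulting filtered $(\varphi,N)$-module with $D_{\mathrm{st}}$ of the \'etale cohomology of the open fibre \cite{Tsu99,Fal02,Bei13}. It is functorial, so it applies to the summand $V_t$.
\end{proof}

At a split point both planes have determinant $\Q_p(-3)$. Their Hodge weights are therefore $\{0,3\}$ and $\{1,2\}$. After an unramified extension of scalars, weak admissibility gives a decomposition of $(\varphi,N)$-modules
\begin{equation}\label{AB}
D=A\oplus B,\qquad \Omega(t)\in A\otimes K .
\end{equation}
The slopes of each summand add up to three, and those of $B$ lie in $[1,2]$. In particular $N^2=0$. Since the monodromy at zero is maximally unipotent, \emph{the disc $|t|<1$ contains no split point}.

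\subsection{The Cartier operator}

For $m<p$ the series $R_m(y)$ lies in $\Z_p[[y]]$. Define
\[
f(y)=\sum_{m=0}^{p-1}R_m(y)t^m=\sum_{k\ge0}f_k(t)y^k,\qquad
g(y)=\frac{\prod_i\Gamma_p(1+d_iy)}{\prod_j\Gamma_p(1+w_jy)},
\]
with the sign of $g$ chosen so that $g(0)=1$. The nonlinear part of $\log\Gamma_p(1+y)$ is $-\sum\zeta_p(k)y^k/k$, summed over odd $k\ge3$ \cite[Section~11.5]{Coh07}. The value $\zeta_p(k)$ is integral unless $p-1$ divides $k-1$. In that case its denominator divides $\sum d_i^k-\sum w_j^k$, because $\sum d_i=\sum w_j$. Since $\zeta_p(3)\equiv B_{p-3}/3$ modulo $p$, we obtain
\[
g(y)=\exp\sum_{k\ge3}\frac{g_ky^k}{k},\quad g_k\in\Z_p,\qquad
\gamma:=\frac{g_3}3\equiv-\frac{B_{p-3}}9\Bigl(\sum d_i^3-\sum w_j^3\Bigr)\pmod p .
\]

\begin{proposition}\label{cartier}
Let $t\ne0$ lie outside the disc of $1$. Choose $s$ with $z(t)^p/z(s)\equiv1\pmod p$, and put $q=p^{-1}\log(z(t)^p/z(s))$. For a fixed sign, the operator $\cC=\pm p^3\varphi^{-1}$ from the fibre at $t$ to the fibre at $s$ satisfies
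\begin{equation}\label{formula}
\cC\,\theta^j\Omega(t)=\Bigl[g(y)e^{qy}\sum_{m=0}^{p-1}(m+y)^jR_m(y)t^m\Bigr]_{y=p\theta}\Omega(s).
\end{equation}
\end{proposition}

\begin{proof}
Near zero the periods of $\Omega$ are the coefficients of $W(\rho,t)=z^\rho\sum_nR_n(\rho)t^n$ modulo $\rho^4$. Separating the multiples of $p$ in the factorials gives
\[
\Lambda^{pn}R_{pn}(p\rho)\,g(p\rho)=\Lambda^nR_n(\rho)\,g(p(n+\rho)).
\]
Also $R_{m+pn}(p\rho)=R_{pn}(p\rho)R_m(p(n+\rho))$. For $z(s)=z(t)^p$, summation over $n$ and $m<p$ gives
\[
g(p\rho)W(p\rho,t)=f(p\theta)g(p\theta)W(\rho,s).
\]
Hence \eqref{formula} defines a horizontal map with eigenvalues $1,p,p^2,p^3$ at zero. The case $j>0$ follows by differentiation, and a change of $s$ contributes the Taylor factor $e^{qy}$.

The coefficient of $\theta^k$ in \eqref{formula} has valuation at least $k-v(k!)$. The coordinates of $\theta^k\Omega$ in the basis $\Omega,\dots,\theta^3\Omega$ are integral polynomials of degree at most $k$ in $t/(1-t)$. The series therefore converges outside a smaller disc around $1$. Its composite with $\varphi$ is a horizontal endomorphism on that region, and extends across the disc of $1$, where the connection is unipotent. It is thus algebraic, and scalar by irreducibility; this is Dwork's uniqueness argument \cite{Dwo89}. Both operators multiply the pairing by $p^3$, so the scalar is $\pm p^3$.
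\end{proof}

The conditions on slopes in \eqref{AB} are symmetric, and from now on slopes refer to $\cC$. Where $f_0\ne0$, put
\[
\log\frac{f(y)}{f_0}=L_1y+L_2y^2+L_3y^3+\cdots,\qquad
a(t)=-\frac{\theta f_0}{f_0}-\frac t{1-t}.
\]
Then $L_2=\Delta/(2f_0^2)$, where $\Delta=2f_0f_2-f_1^2$.

\section{Split points in residue discs}\label{discs}

\subsection{Nonsingular discs}

For $t(1-t)\in\cO^\times$, let $M_t$ be the lattice spanned by $\Omega,\dots,\theta^3\Omega$. It is self-dual and contains every $\theta^k\Omega$. Write \eqref{formula} for $j=0$ as
\begin{equation}\label{pi}
\cC\Omega(t)=\sum_k\pi_k\theta^k\Omega(s).
\end{equation}
Then $\pi_k\in p^k\cO$ for $k\le3$ and $\pi_k\in p^4\cO$ for $k\ge4$. The same divisibilities hold for all $j$. Let $\sigma$ be the Frobenius automorphism of $\Q_p^{\mathrm{ur}}$.

\begin{proposition}\label{ordinary}
Let $\bar t\in\overline\F_p\setminus\{0,1\}$ satisfy $f_0(\bar t)\ne0$. Suppose that the reduction of $L_2$ has ramification index at most $p-2$ at $\bar t$. Then the disc of $\bar t$ contains at most one split point $t$. This point is unramified and satisfies
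\begin{align}
p^{-1}\log(z^p/\sigma z)&\equiv-L_1(t)\pmod{p^2},\label{first}\\
L_2(t)&\equiv p\,(L_3(t)+\gamma)\,a(t)^p\pmod{p^2}.\label{second}
\end{align}
In particular $\Delta(\bar t)=0$.
\end{proposition}

\begin{proof}
Work on the discs conjugate to the given one. Modulo $p$, the operator $\cC$ sends $\theta^j\Omega(t)$ to $\theta^jf_0(t)\,\Omega(s)$. Dwork's unit-root construction \cite{Dwo69,Kat73} gives a horizontal functional $\lambda$ of slope zero such that $y_0=\lambda(\Omega)$ is a unit and
\begin{equation}\label{dwork}
\theta^jy_0/y_0\equiv\theta^jf_0/f_0\pmod p .
\end{equation}
By duality, $\lambda$ is the pairing with a horizontal vector of slope three that is primitive in every $M_t$. Since $\cC(M_t\cap\ker\lambda)\subset pM_s$, the other two slopes lie in $[1,2]$. In \eqref{AB}, the plane $A$ must be the part of slopes $0,3$, and $B$ the remaining part. Define $A$ and $B$ in this way, and put
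\[
\beta(t)=\pr_B\Omega(t)/y_0(t),\qquad \cB_t=\pr_B(M_t\cap\ker\lambda).
\]
Every split point is a zero of $\beta$. The lattice $\cB_t$ has basis $\theta\beta,\theta^2\beta$ and contains $\theta^k\beta$ for $k\ge1$. Moreover $\cC\cB_t\subset p\cB_s$.

We first prove uniqueness. Let $Z$ be the set of $t$ with $\beta(t)\in p^2\cB_t$. For $t\in Z$, let $b(t)\in\cO/p$ be the coefficient of $p^2\theta^2\beta$ in $\beta(t)$. Define $s(t)$ by $z(s)=z^p\exp(pL_1(t))$, so that $\pi_1=0$ and $\pi_2=p^2f_0L_2$. Projection of \eqref{pi} gives, for a unit $c$,
\[
c\,\cC\beta(t)\equiv\beta(s)+p^2L_2(t)\,\theta^2\beta(s)
\pmod{p^2\cO\,\theta\beta(s)+p^3\cB_s}.
\]
For $t\in Z$ the left side lies in $p^3\cB_s$. Hence
\begin{equation}\label{iterate}
s(Z)\subset Z,\qquad b(s(t))\equiv-L_2(t)\pmod p .
\end{equation}

Call $t,t'$ \emph{close} if $r=v(t'-t)>1/(p-1)$. With $h=\log(t'/t)$, Taylor's formula then gives $\cB_{t'}=\cB_t$ and
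\[
\beta(t')-\beta(t)=h\,\theta\beta(t)+\sum_{k\ge2}\frac{h^k}{k!}\theta^k\beta(t).
\]
The first term has valuation exactly $r$ in $\cB_t$, and the others have larger valuation. Thus $\beta$ takes different values at distinct close points. If two close points lie in $Z$, then $r\ge2$ and $b(t')=b(t)$.

For points of one disc we have $v(s(t')-s(t))\ge\min(pr,r+1)$. The disc therefore contains a unique periodic point $t_0$ of $s$. It is unramified, and its orbit attracts the orbit of every point in the disc. If $Z$ meets the disc, then $t_0\in Z$ by \eqref{iterate} and continuity. Suppose that some $t\in Z$ in the disc is not close to $t_0$. Replace $(t,t_0)$ by the last pair of iterates that are not close. Their images are close points of $Z$, so \eqref{iterate} gives $L_2(t)\equiv L_2(t_0)$ modulo $p$. If $e$ is the ramification index in the statement, then
\[
v(L_2(t)-L_2(t_0))=e\,v(t-t_0)\le e/(p-1)<1,
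\]
because $t_0$ is unramified. This is a contradiction. All zeros of $\beta$ in the disc are thus close to $t_0$, so there is at most one. The set of zeros is Galois stable, so this zero $t$ is unramified, and $\sigma t$ is also a zero.

Now take $s=\sigma t$ in \eqref{pi}. At $s$, the projections of $\theta\Omega$ and $\theta^2\Omega$ form a basis of $\cB_s$. Hence $A$ contains a vector $\xi=\theta^3\Omega+a_2\theta^2\Omega+a_1\theta\Omega$ with $a_1,a_2\in\cO$. Since $\pr_B\cC\Omega(t)=0$,
\begin{equation}\label{relations}
\pi_1\equiv a_1\pi_3,\qquad \pi_2\equiv a_2\pi_3\pmod{p^4}.
\end{equation}
The vector $\theta(\Omega/y_0)$ lies in $\ker\lambda$ and is orthogonal to $\Omega\in A$. It therefore lies in $B=A^\perp$. Pairing it with $\xi$, and using \eqref{yukawa} and \eqref{dwork}, gives $a_2\equiv a(s)\equiv a(t)^p$ modulo $p$. Finally,
\[
f(y)g(y)e^{qy}=f_0\exp\bigl((L_1+q)y+L_2y^2+(L_3+\gamma)y^3+\cdots\bigr).
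\]
The first relation in \eqref{relations} gives \eqref{first}, and the second then gives \eqref{second}.
\end{proof}

\begin{lemma}\label{nonordinary}
If $\bar t\ne0,1$ is a simple root of $f_0$ modulo $p$ and $\Delta(\bar t)\ne0$, then its disc contains no split point.
\end{lemma}

\begin{proof}
We compute the slopes at an unramified point. There $\cC M_t\subset\cO\Omega+pM_s$ and $\cC\Omega\in pM_s$, so all slopes are positive. Modulo $p$, the operator $p^{-1}\bigwedge^2\cC$ has image in the line of $\Omega\wedge\theta\Omega$. By \eqref{formula} it acts on this line by
\[
f_0^2+f_0\,\theta f_1-f_1\,\theta f_0=-f_1\,\theta f_0\ne0 .
\]
The two smallest slopes therefore add up to one, and both lie in $(0,1)$. In \eqref{AB} they would both belong to $A$, whose slopes add up to three.
\end{proof}

\subsection{The conifold disc}

\begin{proposition}\label{conifold}
If $f_0(1)$ is a unit, the disc $0<|1-t|<1$ contains no split point.
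\end{proposition}

\begin{proof}
Put $u=1-t$, $\partial=d/du$ and $S=\Z_p[[u]]$. The exponents at $u=0$ are $0,1,1,2$. The sections
\[
\Omega,\qquad \partial\Omega,\qquad u\partial^2\Omega,\qquad \partial(u\partial^2\Omega)
\]
span a self-dual $S$-lattice. It is stable under $u\partial$, with nilpotent residue. For the lift $u\mapsto u^p$, the matrix of $\cC$ in this basis is analytic on $\{|u|\le1,\ |t|=1\}$ by Proposition~\ref{comparison}. Its Gauss norms can be read from \eqref{formula}. Hence it has entries in $S$, the component along the basis vector of order $k$ is divisible by $p^k$, and $\cC\Omega\equiv f_0\Omega$ modulo $p$.

Since $f_0\in S^\times$, we can construct $\lambda$, $y_0$, $A$, $B$ and $\beta$ as before. The lattice $\cB$ now has basis $\partial\beta,u\partial^2\beta$, and the residue sends the first vector to the second. The operator $p^{-1}\cC$ preserves $\cB$, and its image modulo $p$ lies in the line of $\partial\beta$. As the residue is nonzero, its slopes are $0$ and $1$. The unit-root construction applies again. It gives a horizontal functional $\lambda_1\colon\cB\to S$ with $\lambda_1(\partial\beta)\in S^\times$. Let $\lambda_2$ be the other eigenfunctional, normalized so that
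\[
\beta_1=\lambda_1(\beta)=\sum_nc_nu^n,\qquad
\beta_2=\lambda_2(\beta)=\beta_1\log u+h,\qquad h=\sum_nh_nu^n .
\]
The functionals $\lambda_1,\lambda_2$ form a basis of the dual of $\cB/u\cB$. The exponents give $c_0=0$. A split point is a common zero of $\beta_1$ and $h$.

Modulo $p\cB$, the section $\cC\beta$ is a constant unit times $\beta(u^p)$. Applying $\lambda_1$ gives $pc_{pn}\equiv\epsilon c_n$ modulo $p$, for a unit $\epsilon$. Applying $\lambda_2$ at $u=0$ gives $h_0\in p\Z_p$. Together with $\partial\beta_1\in S^\times$, this shows that
\[
v(c_n)\ge-v(n),\qquad v(c_{p^j})=-j .
\]
The nonzero zeros of $\beta_1$ therefore have valuations $r_j=1/(p^{j-1}(p-1))$, for $j\ge1$.

Write $\partial\beta_2/\partial\beta_1=\log u+k(u)$. Then $k(0)\in\Z_p$. The Wronskian of $\partial\beta_1$ and $\partial\beta_2$ lies in $u^{-1}S$, so $\partial k\in S$. Now $\partial h=k\,\partial\beta_1-\beta_1/u$. For $n\ge2$, the coefficient of $u^{n-1}$ in $k\,\partial\beta_1$ has valuation at least $-\lfloor\log_p(n-1)\rfloor$. Hence
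\[
v(h_n)\ge-2\lfloor\log_pn\rfloor\quad(n\ge1),\qquad v(h_{p^j})=-2j\quad(j\ge1).
\]
The function $i\mapsto p^ir_j-2i$ has its unique minimum over the integers at $i=j$, and this minimum is negative. Thus $h_{p^j}u^{p^j}$ is the unique dominant term of $h$ when $v(u)=r_j$. So $h$ does not vanish there.
\end{proof}

\subsection{The disc at infinity}

Put $x=1/t$. For an exponent $\alpha$, define
\[
c_\alpha(n,\varepsilon)=\prod_{i=1}^4\frac{(\alpha+\varepsilon)_n}{(1+\alpha-\alpha_i+\varepsilon)_n},\qquad
F_\alpha=\sum_nc_\alpha(n,0)x^n,\qquad
G_\alpha=\sum_n\partial_\varepsilon c_\alpha(n,0)x^n .
\]
Then $x^\alpha F_\alpha$ solves $\mathcal L$, and so does $x^\alpha(F_\alpha\log x+G_\alpha)$ when $\alpha$ is repeated. Except for $X_{2,2,2,2}$, there is a basis of $D$ in which
\[
\Omega=\sum_\alpha x^\alpha\bigl(F_\alpha e_\alpha+(F_\alpha\log x+G_\alpha)n_\alpha\bigr),
\]
where $n_\alpha$ occurs only for repeated exponents. For $H=\sum H_nx^n$, put $v_r(H)=\min_n(v(H_n)+nr)$. We say that $H$ is \emph{small} at $x$ if $v(H(x))>v_r(H)$, where $r=v(x)$.

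\begin{proposition}\label{infinity}
For each family and its prime in Table~\ref{tab1}, the disc $0<|x|<1$ contains no split point.
\end{proposition}

\begin{proof}
For $X_{2,2,2,2}$ we have $N^3\ne0$. For the other families use the lift $x\mapsto x^p$. Let $\alpha'$ be the exponent with $p\alpha'\equiv\alpha$ modulo $\Z$. Comparing coefficients of $x^\alpha$ in \eqref{formula} gives
\[
\cC e_\alpha=k_\alpha e_{\alpha'}+k'_\alpha n_{\alpha'},\qquad \cC n_\alpha=pk_\alpha n_{\alpha'}.
\]
Here $k_\alpha$ is a unit times $R_m(-p\alpha')$, with $m=p\alpha'-\alpha$. Its valuation is the number of exponents smaller than $\alpha'$, counted with multiplicity, and $v(k_\alpha')\ge v(k_\alpha)$. For $X_{12,2}$ this count holds for $\alpha'\in\{\alpha_1,\alpha_2\}$, which is all we use.

For $X_8$ and $X_{12,2}$, priming exchanges $\alpha_1$ and $\alpha_2$. This gives two slopes equal to $1/2$, which is incompatible with \eqref{AB}. For $X_{3,3}$ and $X_{6,6}$ the slopes are $0,1,2,3$. The operator $N$ carries slope two to slope three, so it does not preserve $B$.

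For the remaining families we need a recursion. Let $r<1/(p-1)$, and let $m_1$ be the degree of $f_0$ modulo $p$. For $m>m_1$ the operator $R_m(p\theta)$ is divisible by $p$. On the circle $v(x)=r$, the constant term of $R_{m_1}(p\theta)t^{m_1}$ therefore strictly dominates the rest of \eqref{formula}. For a unit $c$, we obtain
\begin{align}
k_\alpha x^\alpha F_\alpha(x)&=c\,x^{p\alpha'-m_1}\bigl(F_{\alpha'}(x^p)+E_1\bigr),\label{recF}\\
pk_\alpha x^\alpha G_\alpha(x)&=c\,x^{p\alpha'-m_1}\bigl(G_{\alpha'}(x^p)+E_2+E_3\bigr),\label{recG}
\end{align}
the second equation being for repeated exponents. The error terms satisfy
\[
v_r(E_1)>v_{pr}(F_{\alpha'}),\qquad v_r(E_2)>v_{pr}(G_{\alpha'}),\qquad v_r(E_3)\ge v_{pr}(F_{\alpha'}).
\]
In particular, $F_\alpha$ is small at $x$ exactly when $F_{\alpha'}$ is small at $x^p$. Iterating $x\mapsto x^p$ extends parts (i) and (ii) of Lemma~\ref{polygons} from $r\ge1/(p-1)$ to all $r>0$.

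Call the part of $D$ belonging to $\alpha_1,\alpha_4$ outer, and the part belonging to $\alpha_2,\alpha_3$ inner. For $X_5$, $X_6$, $X_{10}$ and $X_{4,2}$, the outer slopes are $0,3$ and the inner slopes are $1,2$. At a split point both inner periods vanish. For $X_{4,3}$, $X_{6,4}$, $X_{3,2,2}$ and $X_{6,2}$, the outer slopes are $3/2,3/2$ and the inner slopes are $1,2$. At a split point both inner periods or both outer periods vanish. The extended Lemma~\ref{polygons} excludes all these cases.

It remains to treat $X_{4,4}$. Use the subscripts $-$ and $+$ for the exponents $1/4$ and $3/4$, which priming exchanges. We have $v(k_-)=2$ and $v(k_+)=0$, so the slopes are $1,1,2,2$. Invariance under monodromy makes both blocks isotropic, and gives $\langle n_-,n_+\rangle=0$ and $\langle e_-,n_+\rangle=\langle e_+,n_-\rangle\ne0$. The coefficient of $x$ in $\langle\Omega,\theta\Omega\rangle=0$ gives $\langle e_-,e_+\rangle=-4\langle e_-,n_+\rangle$. The slope-one part is isotropic and has a basis $e'_\pm=e_\pm+\mu_\pm n_\pm$. Hence $\mu_+-\mu_-=4$.

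Since $N$ has rank two, it is nonzero on $A$. So $A$ is spanned by a vector $e'_-+\xi e'_+$ generating a Frobenius-stable line, and by its image under $N$. Stability gives $v(\xi)=1$. At a split point,
\begin{equation}\label{Kpoint}
x^{1/2}F_+=\xi F_-,\qquad F_-G_+-F_+G_-=4F_-F_+ .
\end{equation}
Put $\delta(r)=r/2+v_r(F_+)-v_r(F_-)-1$. For $r<1/6$, equation \eqref{recF} gives $\delta(r)=-\delta(7r)$. Lemma~\ref{polygons}(iii) and iteration now give three facts. If $F_-$ is small, then $F_+$ is not and $\delta(r)<0$. If $F_+$ is small, then $F_-$ is not and $\delta(r)>0$. The zeros of $\delta$ are $r=2/7^j$, for $j\ge0$. The first equation of \eqref{Kpoint} therefore forces $r=2/7^j$, with neither series small.

For $j=0$, both quotients $G_\pm/F_\pm$ have positive valuation. For $j\ge1$, Lemma~\ref{polygons}(iii) and \eqref{recG} show by induction that one quotient has valuation $-j$ and the other has valuation at least $1-j$. Their difference is never the unit $4$.
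\end{proof}

\section{The fourteen families}\label{families}

\subsection{The local classification}

Table~\ref{tab1} gives the chosen prime and the reductions of $f_0$ and $\Delta$. These are computed from the at most eleven terms of $f$.

\begin{table}[ht]
\centering\small
\begin{tabular}{llllll}
\toprule
Family & $w$ & $\alpha_1,\alpha_2$ & $p$ & $f_0\bmod p$ & $\Delta/(t(t-1)^2)\bmod p$\\
\midrule
$X_{2,2,2,2}$ & $1^8$ & $1/2,\ 1/2$ & 5 & $1+t+t^2$ & $4$\\
$X_{4,2}$ & $1^6$ & $1/4,\ 1/2$ & 5 & $1+2t$ & $4t$\\
$X_{3,2,2}$ & $1^7$ & $1/3,\ 1/2$ & 5 & $1+2t$ & $4t$\\
$X_{6,4}$ & $1^3,2^2,3$ & $1/6,\ 1/4$ & 5 & $1$ & $4$\\
$X_{6,2}$ & $1^5,3$ & $1/6,\ 1/2$ & 5 & $1$ & $t-2$\\
$X_{12,2}$ & $1^4,4,6$ & $1/12,\ 5/12$ & 5 & $1$ & $t-2$\\
$X_{3,3}$ & $1^6$ & $1/3,\ 1/3$ & 7 & $1+t+t^2$ & $4(t+1)(t^2-t-1)$\\
$X_{4,3}$ & $1^5,2$ & $1/4,\ 1/3$ & 7 & $1+5t$ & $5(t-3)^2$\\
$X_6$ & $1^4,2$ & $1/6,\ 1/3$ & 7 & $1+5t$ & $5(t-3)^2$\\
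$X_{4,4}$ & $1^4,2^2$ & $1/4,\ 1/4$ & 7 & $1+4t$ & $(t-3)^3$\\
$X_{6,6}$ & $1^2,2^2,3^2$ & $1/6,\ 1/6$ & 7 & $1+4t$ & $(t-3)^3$\\
$X_5$ & $1^5$ & $1/5,\ 2/5$ & 11 & $1-t+t^2$ & $5(t-7)^2(t-8)(t^2+4t+8)$\\
$X_8$ & $1^4,4$ & $1/8,\ 3/8$ & 11 & $1+7t$ & $7(t-5)(t-7)(t^3-3t^2+2t+7)$\\
$X_{10}$ & $1^3,2,5$ & $1/10,\ 3/10$ & 11 & $1+2t$ & $2(t-2)(t+1)(t^3+t^2+5t+7)$\\
\bottomrule
\end{tabular}
\caption{The families. The factors in the last column are irreducible modulo $p$.}\label{tab1}
\end{table}

\begin{theorem}\label{local}
Let $p$ be the prime assigned to the family in Table~\ref{tab1}. The families $X_{3,3}$, $X_{4,3}$ and $X_{12,2}$ each have at most one split point in $U(\Qb_p)$. It lies in $\Z_p$ and satisfies, respectively,
\[
t\equiv-1/8\pmod{7^2},\qquad t\equiv-4\pmod{7^3},\qquad t\equiv37\pmod{5^3}.
\]
The other eleven families have no split point.
\end{theorem}

\begin{proof}
In every row, $f_0$ is squarefree and prime to $\Delta$ modulo $p$, and $f_0(1)\ne0$. The disc of zero was excluded after \eqref{AB}. Lemma~\ref{nonordinary} and Propositions~\ref{conifold} and~\ref{infinity} leave only the discs of Proposition~\ref{ordinary}.

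We check its hypothesis on ramification. The reduction of $L_2$ is nonconstant of degree at most $p-1$. Index $p-1$ at $\bar t$ would give
\[
\Delta-cf_0^2=c'(t-\bar t)^{p-1},\qquad c'\ne0 .
\]
Since $\Delta$ has a root at $0$ and a double root at $1$, we get $c\ne0$ and $2f_0'(1)/f_0(1)=-1/(1-\bar t)$. Thus $f_0'(1)\ne0$ and $\bar t\in\F_p$. Evaluation at $0$ and $1$ then gives $f_0(1)^2=1$. In each row where $L_2$ has degree $p-1$, either $f_0=1$ or $f_0(1)^2\ne1$. The hypothesis therefore holds.

A split point thus reduces to a root $\bar t\ne0,1$ of the last column. Congruence \eqref{first}, read modulo $p$, determines it modulo $p^2$. Congruence \eqref{second} then requires the vanishing of
\[
\kappa=L_2(t)/p-(L_3(t)+\gamma)a(t)^p\in\overline\F_p .
\]
Table~\ref{tab2} lists these values, computed from Table~\ref{tab3}. Only three discs remain, and their residues lie in $\F_p$. Finally we read \eqref{first} modulo $p^2$. For $X_{4,3}$ we have $L_1(45)\equiv12$ modulo $49$, which gives $t\equiv-4$ modulo $7^3$. For $X_{12,2}$ we have $L_1(12)\equiv0$ modulo $25$. Then $z^4\equiv1$ and $t\equiv37$ modulo $5^3$.
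\end{proof}

\begin{table}[ht]
\centering\small
\begin{tabular}{ll}
\toprule
Family & Pairs $(t\bmod p^2;\ \kappa)$\\
\midrule
$X_{6,2}$ & $(12;\,3)$\\
$X_{12,2}$ & $(12;\,0)$\\
$X_{3,3}$ & $(6;\,0)$,\quad $(\vartheta(1+28\vartheta);\ 5+5\vartheta)$\\
$X_{4,3}$ & $(45;\,0)$\\
$X_6$ & $(45;\,1)$\\
$X_{4,4}$ & $(3;\,1)$\\
$X_{6,6}$ & $(3;\,5)$\\
$X_5$ & $(18;\,5)$,\quad $(8;\,1)$,\quad $(\vartheta(1+11(2+3\vartheta));\ 1+5\vartheta)$\\
$X_8$ & $(16;\,1)$,\quad $(51;\,5)$,\quad $(\vartheta(1+11(4+10\vartheta+9\vartheta^2));\ 8+\vartheta+\vartheta^2)$\\
$X_{10}$ & $(35;\,1)$,\quad $(21;\,6)$,\quad $(\vartheta(1+11(3+5\vartheta+3\vartheta^2));\ 1+3\vartheta)$\\
\bottomrule
\end{tabular}
\caption{The second congruence. Here $\vartheta\in\Q_p^{\mathrm{ur}}$ is a root of the nonlinear factor in Table~\ref{tab1}, read with the displayed integer coefficients.}\label{tab2}
\end{table}

\subsection{Attractors and Galois representations}

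The last point of $X_{12,2}$ is removed by a global argument. We use Pan's theorem \cite[Theorem~1.0.4]{Pan22}. For $\ell\ge5$, it states that an irreducible odd two-dimensional representation of $G_\Q$, finitely ramified and de Rham at $\ell$ with distinct weights, comes from a cuspidal eigenform up to twist.

\begin{lemma}\label{global}
Let $t\in U(\Q)$, and suppose that $V_{t,\ell}\otimes\Qb_\ell$ is reducible for some $\ell\ge5$. Then $t$ is split at every prime, and the family is not $X_{12,2}$.
\end{lemma}

\begin{proof}
The determinant of a constituent of dimension $r$ is a Tate character up to finite order. Purity makes the sum of its weights equal to $3r/2$. So there is an irreducible plane $W$, with weights $\{0,3\}$ or $\{1,2\}$. If $W$ were isotropic, the quotient $W^\vee(-3)$ would have the same weights, which is impossible. Hence $V=W\oplus W^\perp$, and both planes have determinant $\Q_\ell(-3)$. Pan's theorem gives
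\[
V_{t,\ell}\otimes\Qb_\ell\simeq\rho_{\mathsf f}\oplus\rho_{\mathsf g}(-1)
\]
for newforms $\mathsf f$ and $\mathsf g$ of weights four and two. The traces of $V_t$ are rational, so any Galois conjugate of the pair $(\mathsf f,\mathsf g)$ gives the same representation. Comparison of weights shows that both forms are rational. Chebotarev's theorem gives the same constituents over $\Q_p$ for every $p$. The preceding argument makes the sum orthogonal.

For $X_{12,2}$, Theorem~\ref{local} now gives $t\equiv37$ modulo $125$. Take $s=t$ in \eqref{pi}. The unit eigenvalue of $\cC$ is $\sum_k\pi_k\theta^ky_0/y_0$. For $k\ge1$, relation \eqref{relations} gives $\pi_k\in5^3\Z_5$, and \eqref{dwork} gives $\theta^ky_0\in5\Z_5$. Modulo $625$, the unit eigenvalue is therefore
\[
f_0(t)\equiv1+285t+195t^2\equiv1 .
\]
The trace of $\cC$ on $A$ is thus $126$ modulo $625$. Up to sign, this trace is the integer $a_5(\mathsf f)$ \cite{Sai97}. This contradicts Deligne's bound $|a_5(\mathsf f)|\le2\cdot5^{3/2}<23$.
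\end{proof}

\begin{theorem}\label{main}
Consider the absolute rank-two attractors $t\in\mathbb C\setminus\{0,1\}$ in the fourteen hypergeometric families.
\begin{enumerate}
\item[(i)] The family $X_{3,3}$ has exactly one, namely $t=-1/8$.
\item[(ii)] The family $X_{4,3}$ has at most one. It is rational and congruent to $-4$ modulo $7^3$.
\item[(iii)] The other twelve families, including the mirror quintic, have none.
\end{enumerate}
If Hodge classes are absolute, in particular if the Hodge conjecture holds, then these statements hold for all rank-two attractors.
\end{theorem}

\begin{proof}
The $p$-adic realization of an absolute Hodge class is fixed by the Galois group of a finitely generated field containing $t$ \cite[Proposition~2.9]{Del82}. Every embedding of $\Q(t)$ in $\Qb_p$ extends to a suitable such field, with image in a finite extension of $\Q_p$. Every embedding therefore sends $t$ to a split point. By Theorem~\ref{local}, the family is $X_{3,3}$, $X_{4,3}$ or $X_{12,2}$, and $t$ has only one possible image. Hence $t$ is rational and unique.

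A Galois conjugate of the projector is an absolute Hodge orthogonal projector of rank two whose de Rham realization fixes $F^3$. It is thus the same projector, and $V_{t,5}$ is a reducible representation of $G_\Q$. Lemma~\ref{global} excludes $X_{12,2}$. For $X_{3,3}$, the main theorem of \cite{CS26} gives the splitting at $t=-1/8$ in the category of Andr\'e motives. Its projector is therefore absolute Hodge.
\end{proof}

\begin{corollary}\label{irreducible}
Let $t\in\Q\setminus\{0,1\}$ and $\ell\ge5$. Then $V_{t,\ell}$ is absolutely irreducible, except for $t=-1/8$ in $X_{3,3}$ and for at most one parameter in $X_{4,3}$. That parameter is independent of $\ell$ and congruent to $-4$ modulo $7^3$.
\end{corollary}

\begin{proof}
Combine Lemma~\ref{global} with Theorem~\ref{local}. The point $-1/8$ is split by \cite{CS26}.
\end{proof}

\section{Conclusion}\label{conclusion}

One small prime controls the attractors of each hypergeometric family over every number field. When the exponents are distinct, the orbifold point $t=\infty$ also carries a pure Hodge structure. Its extreme Hodge lines are the monodromy eigenlines for $e^{\pm2\pi i\alpha_1}$, so it is an attractor exactly for $X_6$, $X_{4,3}$ and $X_{6,4}$. The Fermat point of \cite{Moo98,CT26} is therefore the only absolute rank-two attractor of the mirror sextic. Rank-two attractors of a one-parameter family are also the points admitting supersymmetric flux vacua \cite[Appendix~D]{BEKK22}. Under the Hodge conjecture, no smooth mirror quintic admits one.

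Two points are left open here. The first is the existence of the attractor at $t=-4$. The second is the passage from a Hodge splitting to a Galois splitting, which is all that separates Theorem~\ref{main} from a statement about every rank-two attractor.

\appendix

\section{Finite calculations}\label{data}

\subsection{Newton polygons at infinity}

\begin{lemma}\label{polygons}
Let $r=v(x)\ge1/(p-1)$, with $p$ as in Table~\ref{tab1}.
\begin{enumerate}
\item[(i)] For $X_5$, $X_6$, $X_{10}$, $X_{4,3}$ and $X_{6,4}$, the series $F_{\alpha_2}$ and $F_{\alpha_3}$ are not both small at $x$. For $X_{4,3}$, $X_{6,4}$, $X_{3,2,2}$ and $X_{6,2}$, the same holds for $F_{\alpha_1}$ and $F_{\alpha_4}$.
\item[(ii)] For $X_{4,2}$, $X_{3,2,2}$ and $X_{6,2}$, if $F_{1/2}$ is small at $x$, then $G_{1/2}$ is not, and $v_r(G_{1/2})<v_r(F_{1/2})$.
\item[(iii)] For $X_{4,4}$, we have $v_r(F_+)=0$ and $v_r(F_-)=\min(0,4r-2)$. The series $F_+$ is not small, and $F_-$ can be small only at $r=1/2$. At $r=2$, both $v_r(G_\pm)$ are positive. At $r=2/7$, the series $G_-$ is not small, $v_r(G_-)=v_r(F_-)-1$, and $v_r(G_+)>0$.
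\end{enumerate}
\end{lemma}

\begin{proof}
For each $k$, the denominator of $c_\alpha(n,0)$ contains at most three more multiples of $p^k$ than its numerator, and none if $p^k>M(n+1)$. Hence $v(c_\alpha(n,0))\ge-3\log_p(M(n+1))$, and differentiation in $\varepsilon$ loses at most one further logarithm. So only finitely many terms matter for $r\ge1/(p-1)$. Counting factors of $p$ in them gives the following vertices after $(0,0)$, on the segments of slope at most $-1/(p-1)$.
\begin{center}\small
\begin{tabular}{lllll}
\toprule
Family & $F_{\alpha_2}$ & $F_{\alpha_3}$ & $F_{\alpha_1}$ & $F_{\alpha_4}$\\
\midrule
$X_5$ & $(2,-1)$ & $(4,-2)$ & & \\
$X_{10}$ & $(2,-1)$ & $(6,-2)$ & & \\
$X_6$ & $(1,-1)$ & $(3,-2)$ & & \\
$X_{4,3},\ X_{6,4}$ & $(1,-1)$ & $(3,-2)$ & $(1,-1),(4,-3)$ & none\\
$X_{4,2}$ & $(1,-1)$ & & & \\
$X_{3,2,2}$ & $(1,-1)$ & & $(1,-2),(2,-3)$ & $(5,-2)$\\
$X_{6,2}$ & $(2,-1)$ & & $(2,-2),(4,-3)$ & none\\
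$X_{4,4}$ & & & $(4,-2)$ & none\\
\bottomrule
\end{tabular}
\end{center}
A series can be small only at a radius given by one of its slopes. The slopes within each pair in (i) are different, except for the quintic at $r=1/2$. There, with $X=x^2/11$, the two series reduce to $1-X$ and $1+2X-X^2$. These have no common root modulo $11$.

In (ii), let $(n,-1)$ be the vertex of $F_{1/2}$. Exactly one factor of the denominator of $c_{1/2}(n,0)$ is divisible by $p$, so the coefficient of $x^n$ in $G_{1/2}$ has valuation $-2$. It gives the unique dominant term at $r=1/n$. In (iii), the coefficient of $x^4$ in $G_-$ has valuation $-3$ and gives the unique dominant term at $r=2/7$. The coefficients of $G_-$ below degree $4$, and those of $G_+$ below degree $7$, are integral. The later terms have positive valuation in the remaining cases stated.
\end{proof}

\subsection{The truncated series}

Table~\ref{tab3} gives the input for Table~\ref{tab2}. Its entries follow from the recurrence
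\[
R_m(y)=R_{m-1}(y)\prod_{i=1}^2\Bigl(1-\frac1{m+y}+\frac{\alpha_i(1-\alpha_i)}{(m+y)^2}\Bigr).
\]
At a root of $\Delta$ one has $L_3\equiv f_3/f_0-L_1^3/6$ modulo $p$. The calculations were done by hand. As checks, in every row the point $t=1$ satisfies \eqref{first} and $L_3+\gamma\equiv0$ modulo $p$. Also, the two points of \cite{BKSZ22} satisfy \eqref{second} with both sides nonzero.

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{lllll}
\toprule
Family & $f_0-1\ \big/\ f_1$ & $f_2$ & $f_3$ & $\gamma$\\
\midrule
$X_{6,2}$ & $20,15\ \big/\ 19,23$ & $4,8,5,10$ & $2,0,3,1$ & $2$\\
$X_{12,2}$ & $10,20\ \big/\ 19,13$ & $24,13,10,20$ & $2,0,3,1$ & $2$\\
$X_{3,3}$ & $43,29\ \big/\ 19,33,21,42$ & $5,18,8,37$ & $4,0,5,1$ & $5$\\
$X_{4,3}$ & $47,21\ \big/\ 21,19$ & $40,6,4,46,42$ & $4,4,2,5,2$ & $2$\\
$X_6$ & $33,14\ \big/\ 14,12,14,14$ & $40,20,4,46$ & $4,4,2,5,2$ & $2$\\
$X_{4,4}$ & $32\ \big/\ 1,14,7,28,28$ & $32,39,37,29,8$ & $6,5,6,2,5$ & $6$\\
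$X_{6,6}$ & $39\ \big/\ 43,42,21,35,35$ & $39,39,23,22,15$ & $6,5,6,2,5$ & $6$\\
$X_5$ & $98,67,22,11\ \big/$ & $36,23,7,49,70,92,33,88$ & $5,2,2,4,2,3,8,3$ & $9$\\
 & $44,42,87,104,99,99$ & & & \\
$X_8$ & $95,11,88,33\ \big/$ & $16,67,94,34,91,53,66,11,22$ & $1,4,8,9,9,10,9,7,3$ & $8$\\
 & $93,74,119,57,77,110$ & & & \\
$X_{10}$ & $35,11,55\ \big/$ & $96,83,52,118,73,18,116$ & $6,0,4,7,2,1,3,5,9$ & $1$\\
 & $66,10,6,11,55,55,99$ & & & \\
\bottomrule
\end{tabular}
\caption{Coefficients of $t,t^2,\dots$, modulo $p^2$ for $f_0,f_1,f_2$ and modulo $p$ for $f_3$. The last column is $\gamma$ modulo $p$.}\label{tab3}
\end{table}

\end{document}
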